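\documentclass[11pt]{amsart}
\usepackage{amssymb}
\usepackage[colorlinks,linkcolor={blue}]{hyperref}

\def\re{{\mathbb R}}
\def\T{{\mathbb T}}
\def\e{\varepsilon}
\def\ga{\gamma}
\def\Ga{\Gamma}
\def\de{\delta}
\def\ka{\kappa}
\def\om{\omega}
\def\Si{\Sigma}
\DeclareMathOperator{\arsinh}{arsinh}
\DeclareMathOperator{\Hess}{Hess}

\theoremstyle{plain}
\newtheorem{MainThm}{Theorem}
\renewcommand{\theMainThm}{\Alph{MainThm}}
\newtheorem{MainCor}[MainThm]{Corollary}
\swapnumbers
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Lemma}[Thm]{Lemma}
\newtheorem{Proposition}[Thm]{Proposition}
\theoremstyle{definition}
\newtheorem{Definition}[Thm]{Definition}

\title{Embedded Anosov surfaces of every genus $g\ge 2$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\section{Introduction}

In this paper we determine which closed surfaces can be embedded in
$\re^3$ so that the induced metric has an Anosov geodesic flow.

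On any closed surface in $\re^3$ the positive part of the curvature has
integral at least $4\pi$. We follow the idea of Contreras and
Offin~\cite{CO} of deducing hyperbolicity from a uniform lower bound for
the index form. Such a bound involves only weighted averages of the
curvature along geodesics, and this leaves enough room to place all the
positive curvature near finitely many points.

\subsection{Embedded surfaces.}\quad

Surfaces are connected and, unless they are called polyhedral, of class
$C^\infty$. A surface in a riemannian 3-manifold carries the induced
metric. Let $\varphi_t$ be the geodesic flow on the unit tangent bundle
of a closed surface $\Si$, and let $Y$ be its vector field. We say that
$\Si$ is {\it Anosov} if there are a $d\varphi_t$-invariant splitting
$E^s\oplus\langle Y\rangle\oplus E^u$ and constants $C,\lambda>0$ such that
$$
\Vert d\varphi_t|_{E^s}\Vert\le C\,e^{-\lambda t},\qquad
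\Vert d\varphi_{-t}|_{E^u}\Vert\le C\,e^{-\lambda t}
\qquad\text{for all }t\ge0 .
$$

\begin{MainThm}\label{TA}\quad

For every $g\ge2$ there is a closed Anosov surface of genus $g$ embedded
in the euclidean space $\re^3$.
\end{MainThm}

The range of $g$ is optimal. Closed surfaces embedded in $\re^3$ are
orientable, and the sphere and the torus have no Anosov metrics
(Klingenberg~\cite{Kl}). Since the Anosov property is open, we also get:

\begin{MainCor}\label{CB}\quad

Let $g\ge2$.
\begin{enumerate}
\item There is a polynomial on $\re^3$, having $0$ as a regular value,
whose zero set is a closed Anosov surface of genus $g$.
\item Every non-empty open subset of a riemannian 3-manifold contains an
embedded closed orientable Anosov surface of genus $g$.
\end{enumerate}
\end{MainCor}

Anosov metrics with regions of positive curvature go back to
Eberlein~\cite{Eb} and Gulliver~\cite{Gu}. Burns and Donnay~\cite{BD}
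embedded surfaces of every genus in $\re^3$ with ergodic geodesic flow.
Herman asked whether an embedded surface can be Anosov, and Donnay and
Pugh~\cite{DP} answered with examples of very large, unspecified genus;
see also Donnay and Visscher~\cite{DV1}. This left open the problem of
which genera occur. The best previous result that we know is in Donnay
and Visscher~\cite{DV2}. They use invariant cone fields to give an explicit
upper bound for the least genus, and they ask whether another criterion
for hyperbolicity could lower it. By Theorem~\ref{TA} the least genus
is~2. In the round sphere $S^3$, Kourganoff~\cite{Ko} obtained every
genus $g\ge11$.

\subsection{Polyhedral surfaces.}\quad

A {\it polyhedral surface} is a finite simplicial complex of euclidean
triangles in $\re^3$ which is homeomorphic to a closed surface. The
{\it cone angle} at a vertex is the sum of the angles of the triangles at
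that vertex. Theorem~\ref{TA} is deduced from the following smoothing
result.

\begin{MainThm}\label{TC}\quad

Let $P\subset\re^3$ be a polyhedral surface all of whose cone angles are
larger than $2\pi$. Then there are embedded Anosov surfaces
$\Si\subset\re^3$ and homeomorphisms $P\to\Si$ arbitrarily $C^0$ close to
the inclusion of $P$.
\end{MainThm}

The vertices are not assumed to be saddles. Some of them are extreme
points of the convex hull of $P$, and near these any smoothing creates a
definite amount of positive curvature.

The edges of $P$ can be rounded with curvature $K\le0$. Near a vertex we
use a surface which at each distance $r$ is almost a cone, over a
spherical curve that moves slowly with $\log r$. A geodesic passing by
the vertex sweeps an arc of length $\pi$ of this curve. In
section~\ref{Sindex} we give a criterion for hyperbolicity in terms of
the total curvature met during such passages. In section~\ref{Siso} we
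deform a great circle into the link of the vertex in such a way that all
arcs of length $\pi$ get stretched. This is done by iterating
corrugations, in the spirit of Nash~\cite{Na} and Kuiper~\cite{Ku}. Our
corrugations are travelling waves, and they act through the second order
drift familiar from Taylor's swimming sheet~\cite{Ta}.
Section~\ref{Scone} turns the deformation into a smoothing of the vertex,
and section~\ref{Shyp} contains the proofs of the theorems. The polyhedra
needed for Theorem~\ref{TA} are constructed in Appendix~\ref{apa}.

\section{The index form.}\label{Sindex}

Let $\Si$ be a closed oriented riemannian surface with curvature $K$.
Geodesics have unit speed, and along a given geodesic we write $K=K(s)$.
The {\it index form} of the normal field with component $\xi$, on an
interval $J$, is
$$
I_J(\xi)=\int_J\big(\dot\xi^2-K\,\xi^2\big)\,ds .
$$
The functions $\xi$ below are Lipschitz.

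The next proposition is the version for geodesics of the main theorem
of~\cite{CO}. Since we only test normal fields, we include the argument,
which is theirs.

\begin{Proposition}\label{crit}
Suppose that there is $a>0$ such that $I_\re(\xi)\ge a\int\xi^2\,ds$ for
every geodesic and every $\xi$ with compact support. Then $\Si$ is Anosov.
\end{Proposition}

\begin{proof}
A non-zero Jacobi field vanishing at two points, extended by zero, would
have index $0$. Thus there are no conjugate points. Given a geodesic, let
$\xi_n$ solve $\ddot\xi+K\xi=0$ on $[-n,0]$ and on $[0,n]$, with
$\xi_n(0)=1$ and $\xi_n(s)=0$ for $|s|\ge n$. The limits
$U=\lim_n\dot\xi_n(0^-)$ and $S=\lim_n\dot\xi_n(0^+)$ are the slopes of
the two Green bundles. By Eberlein~\cite[Thm.~3.2]{Eb}, a closed surface
without conjugate points is Anosov if and only if $U\ne S$ for every
geodesic. Integrating by parts,
$I_\re(\xi_n)=\dot\xi_n(0^-)-\dot\xi_n(0^+)$. Also
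$$
1=\xi_n(0)^2\le\int\big(\dot\xi_n^2+\xi_n^2\big)\,ds
\le\Big(1+\frac{1+\max|K|}{a}\Big)\,I_\re(\xi_n).
$$
Hence $U-S>0$.
\end{proof}

\begin{Definition}\label{disp}
A geodesic segment, defined on a compact interval $J$, is
{\it dispersing} if there are $s_0\in J$ and $0<\de\le1$ such that
$$
(s-s_0)^2\,|K(s)|\le\frac{\de}{24}\quad\text{on }J,
\qquad\text{and}\qquad
\int_JK\,ds\le-\de\int_J|K|\,ds .
$$
\end{Definition}

This property is preserved when the metric is multiplied by a constant.

\begin{Lemma}\label{hardy}
On a dispersing segment, for every $\xi$,
$$
I_J(\xi)\ge\frac12\int_J\dot\xi^2\,ds-\frac12\,\xi(s_0)^2\int_JK\,ds .
$$
\end{Lemma}

\begin{proof}
Assume that $s_0=0$ and write $\xi=\xi(0)+\zeta$. Then
$$
K\xi^2\le\big(K+\tfrac\de2|K|\big)\,\xi(0)^2+\tfrac3\de\,|K|\,\zeta^2 .
$$
We have $\int_J(K+\frac\de2|K|)\le\frac12\int_JK$. Since $\zeta(0)=0$,
Hardy's inequality $\int_J\zeta^2/s^2\le4\int_J\dot\zeta^2$ applies, and
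it gives $\frac3\de\int_J|K|\,\zeta^2\le\frac12\int_J\dot\xi^2$.
\end{proof}

\begin{Proposition}\label{crit2}
Let $Z\subset\Si$ be an open set such that $K\le0$ on $\Si\setminus Z$.
Suppose that
\begin{enumerate}
\item\label{c1} Every complete geodesic meets $Z\cup\{K<0\}$.
\item\label{c2} There are $T_0,\mu_0>0$ such that the times that any
complete geodesic spends in $Z$ are covered by disjoint compact intervals
$J$, on each of which the geodesic is dispersing, with $|J|\le T_0$ and
$\int_JK\,ds\le-\mu_0$.
\end{enumerate}
Then $\Si$ is Anosov.
\end{Proposition}

\begin{proof}
Let $W=1$ on $Z$ and $W=\min\{1,-K\}$ elsewhere. For $s,s'$ in an
interval $J$ we have
\begin{equation}\label{poinc}
\xi(s)^2\le2\,\xi(s')^2+2\,|J|\int_J\dot\xi^2 .
\end{equation}
By Lemma~\ref{hardy} and~\eqref{poinc} there is $a_1\in\,]0,1]$, depending
only on $T_0$ and $\mu_0$, such that
$I_J(\xi)\ge a_1\int_J(\dot\xi^2+\xi^2)$ on the intervals of
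item~\eqref{c2}. Outside these intervals $-K\ge W$. Therefore
\begin{equation}\label{IW}
I_\re(\xi)\ge a_1\int\big(\dot\xi^2+W\xi^2\big)\,ds .
\end{equation}

The function $W\ge0$ is lower semicontinuous, and it is positive on the
open set $Z\cup\{K<0\}$. Hence $\int_{-n}^nW\,ds$ is a lower
semicontinuous function of the initial vector of the geodesic. By
item~\eqref{c1} and the compactness of the unit tangent bundle, there are
$n$ and $a_2>0$ such that $\int_JW\,ds\ge a_2$ on every geodesic segment
of length $2n$. Averaging~\eqref{poinc} with respect to $W(s')\,ds'$ gives
$\int_J\xi^2\le C\int_J(\dot\xi^2+W\xi^2)$ on these segments, with a
uniform $C$. Add over a partition of $\re$, and use~\eqref{IW} and
Proposition~\ref{crit}.
\end{proof}

\section{Expanding isotopies.}\label{Siso}

Let $\T=\re/\mathbb Z$ and let $S^2\subset\re^3$ be the unit sphere. An
{\it isotopy} is a smooth map $\ga(\theta,\tau)\in S^2$, with
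$\theta\in\T$ and $\tau$ in a compact interval, such that each curve
$\ga^\tau=\ga(\cdot,\tau)$ is an embedding. The subscripts $\theta$,
$\tau$ denote derivatives. Write
$$
q=|\ga_\theta|,\qquad T=\ga_\theta/q,\qquad n=\ga\times T,\qquad
\ka=(T_\theta\cdot n)/q,\qquad v=\ga_\tau\cdot n .
$$
Thus $\ka$ is the geodesic curvature and $v$ is the normal velocity. Let
$d\sigma=q\,d\theta$, and let $\ell(\tau)$ be the length of $\ga^\tau$.
The product $\ka v$ does not depend on the parametrization or the
orientation of the curves. Since $T_\theta=q\,(\ka n-\ga)$,
\begin{equation}\label{first}
(\ga_\tau\cdot T)_\theta=q_\tau+\ka v\,q,
\qquad\qquad \ell'=-\int\ka v\,d\sigma .
\end{equation}
If $c=m\,\ga$, where $m(\theta,\tau)>0$, then
\begin{equation}\label{kv}
(c_{\theta\theta}\cdot n)\,(c_\tau\cdot n)=m^2q^2\,\ka v .
\end{equation}

\begin{Definition}
An isotopy is {\it expanding} at $\tau$ if $\ell(\tau)>\pi$ and
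$$
\int_E\ka v\,d\sigma<0
\qquad\text{for every arc $E\subset\ga^\tau$ of length $\pi$.}
$$
\end{Definition}

This is an open condition. Averaging over the arcs shows that it implies
$\ell'(\tau)>0$.

The {\it saddle isotopy} is the radial projection to $S^2$ of
\begin{equation}\label{saddle}
c^0(\theta,\tau)=(\cos2\pi\theta,\ \sin2\pi\theta,\ \tau\sin4\pi\theta).
\end{equation}
It starts at the equator. For $c^0$ the left side of~\eqref{kv} is
$-12\pi^2\tau\,n_3^2\,\sin^24\pi\theta$, where $n_3\ne0$ is the third
component of $n$. So the saddle isotopy is expanding at every $\tau>0$.

\begin{Proposition}\label{expand}
Let $\Ga$ be an isotopy on $[0,1]$ which is expanding at $\tau=1$, and
suppose that $\Ga^1$ has length larger than $2\pi$. Then there is an
isotopy $\ga$ on $[0,1]$ which is expanding at every $\tau\in\,]0,1]$ and
which, up to the parametrization of the curves, coincides with the saddle
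isotopy near $\tau=0$ and with $\Ga$ near $\tau=1$.
\end{Proposition}

The proof needs two lemmas, in which an isotopy is replaced by a normal
graph. Suppose that $\ga$ has constant speed, $q=\ell(\tau)$. The
{\it normal graph} of a function $y(\theta,\tau)$ is
$\tilde\ga=\cos y\;\ga+\sin y\;n$. It is an isotopy if $\sup|y|$ is small
enough, whatever the size of the derivatives of $y$. With
$\hat n=\cos y\;n-\sin y\;\ga$ we have
\begin{equation}\label{graph}
\begin{aligned}
\tilde\ga_\theta&=\ell\,(\cos y-\ka\sin y)\,T+y_\theta\,\hat n,\\
\tilde\ga_\tau&=\big((\ga_\tau\cdot T)\cos y+(n_\tau\cdot T)\sin y\big)\,T
+(v+y_\tau)\,\hat n .
\end{aligned}
\end{equation}
Quantities associated to $\tilde\ga$ carry a tilde. Fix a smooth function
$F:\T\to\re$, a rounded zigzag, whose derivative $f=F'$ satisfies
$$
|f|\le1,\qquad \int_\T f^2=\tfrac34 .
$$

The first lemma makes the total length increase.

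\begin{Lemma}\label{length}
Under the hypotheses of Proposition~\ref{expand} there are an isotopy
$\ga$ on $[0,1]$ and $0<\alpha<\beta<1$ such that $\ell'>0$ on $]0,1]$,
the curves of $\ga$ are those of the saddle isotopy on $[0,\alpha]$ and
those of $\Ga$ on $[\beta,1]$, and $\ga$ is expanding on
$]0,\alpha]\cup[\beta,1]$.
\end{Lemma}

\begin{proof}
We claim that a smooth simple closed curve in $S^2$ of length $L_0>2\pi$
is isotopic to the equator through curves of length at most $L_0$. We use
Grayson's theorem~\cite{Gr}: under the curve shortening flow on a closed
surface, an embedded closed curve stays embedded, and either it converges
to a point in finite time, or it exists for all time and its curvature
tends to zero uniformly. The flow does not increase length.

In the first case the curve enters a small disc. In normal coordinates at
the centre of the disc, homotheties of ratio less than one do not
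increase length. Choose a planar isotopy from the curve to a round circle
about the origin. Shrink the curve so much that the correspondingly
shrunk isotopy has lengths less than $L_0$, follow this isotopy, and then
move the circle through parallels to a great circle. In the second case
the curve becomes $C^1$ close to a great circle, which is covered only
once because the curve is simple. It is then the normal graph of a $C^1$
small function over that circle, and scaling the function to zero keeps
the length close to $2\pi$. In both cases a rotation finishes the proof
of the claim.

Choose $\tau_0<1$ such that $\Ga$ is expanding on $[\tau_0,1]$ and
$\Ga^{\tau_0}$ has length $L_0>2\pi$. Follow the saddle isotopy for a
short time, return to the equator, go to $\Ga^{\tau_0}$ by the claim, and
then follow $\Ga$. Slowing down at the junctions we obtain an isotopy on
$[0,1]$ with the required behaviour near both ends, whose length
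satisfies $L(\tau)<L(1)$ for $\tau<1$. Give its curves constant speed.

Take $\alpha$ small, and $\beta$ so close to $1$ that also $L<L(\beta)$ on
$[0,\beta[$. There is a smooth function $L_1$ with $L_1'>0$ on $]0,1]$,
with $L_1>L$ on $]\alpha,\beta[$ and $L_1=L$ elsewhere, and such that
$\sqrt{L_1-L}$ is smooth. Indeed, let $L_1-L$ be $e^{-1/(\tau-\alpha)}$
just after $\alpha$ and $e^{-1/(\beta-\tau)}$ just before $\beta$, and in
between let $L_1$ rise quickly to almost $L(\beta)$.

The function $\Lambda(a)=\int_\T\sqrt{1+a^2f^2}$ is even and proper, and
its only critical point is a non-degenerate minimum at $0$. So
$\Lambda-1$ is the square of a diffeomorphism of $\re$. Hence
$L\,\Lambda(a)=L_1$ for a smooth function $a(\tau)$ supported in
$[\alpha,\beta]$. Take the normal graph of $y=L\,a\,F(N\theta)/N$, where
$N$ is a large integer. By~\eqref{graph} its speed has the form
$G(\theta,\tau,N\theta,1/N)$, where $G$ is smooth, is periodic in its
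third variable, and
$$
G(\theta,\tau,\phi,0)=L\sqrt{1+a^2f(\phi)^2}.
$$
As $N\to\infty$ its length converges to $L_1$ in $C^1([\alpha,\beta])$,
so it has positive derivative for large $N$. Outside $]\alpha,\beta[$
nothing has changed.
\end{proof}

It remains to distribute the growth of the length evenly along the
curves. A {\it slip} of an isotopy is a smooth function $b(\theta,\tau)$,
$\theta\in\T$, such that
$$
b_\theta=(\ka v+\ell'/\ell)\,q .
$$
Two slips differ by a function of $\tau$. By~\eqref{first}, one slip is
\begin{equation}\label{slip}
\ga_\tau\cdot T-\int_0^\theta\big(q_\tau-q\,\ell'/\ell\big)\,d\theta .
\end{equation}
If the arc $E$ from $\theta_1$ to $\theta_2$ has length $\pi$, then
\begin{equation}\label{arc}
\int_E\ka v\,d\sigma=b(\theta_2,\tau)-b(\theta_1,\tau)-\pi\,\ell'/\ell .
\end{equation}
So we want the oscillation of $b$ along each curve to be small.

\begin{Lemma}\label{wave}
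Let $\ga$ be an isotopy with constant speed and let $b$ be a slip of
$\ga$. Let $A(\theta,\tau)$ be a smooth function, and let $\psi(\tau)$ be
an affine function of slope $\psi'\in\{0,1\}$. For $\eta>0$ and
$N\in\mathbb N$ let $\tilde\ga$ be the normal graph of
$$
y=\frac\eta N\,\ell\,A\,F(\phi),\qquad
\phi=N\big(\theta-\eta^{-2}\psi(\tau)\big).
$$
Then $\tilde q=\ell+o(1)$, $\ \tilde\ell'=\ell'+o(1)$, and $\tilde\ga$
has a slip
$$
\tilde b=b-\psi'\,\ell A^2\,\big(\tfrac38+\tfrac12f(\phi)^2\big)+o(1).
$$
Here $o(1)$ denotes a function which is uniformly as small as we wish if
first $\eta$ is taken small and then $N$ is taken large.
\end{Lemma}

\begin{proof}
Write $u=\psi'/\eta^2$, $\ B=\psi'\,\ell A^2$ and $f=f(\phi)$.
By~\eqref{slip} we can assume that $b=\ga_\tau\cdot T$. For fixed $\eta$,
$$
y=O(\tfrac1N),\qquad y_\theta=\eta\,\ell Af+O(\tfrac1N),\qquad
y_\tau=-u\,\eta\,\ell Af+O(\tfrac1N).
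$$
By~\eqref{graph}, $\tilde q=G(\theta,\tau,\phi,1/N)$, where $G$ is smooth,
is periodic in $\phi$, and
$$
G(\theta,\tau,\phi,0)=\ell\,\sqrt{1+\eta^2A^2f(\phi)^2}.
$$
From these formulas and~\eqref{graph} we get
\begin{equation}\label{w1}
\tilde q=\ell+o(1),\qquad
u\,(\tilde q-\ell)=\tfrac12Bf^2+o(1),\qquad
\tilde\ga_\tau\cdot\tilde T=b-Bf^2+o(1).
\end{equation}
The operator $\partial_\tau+u\,\partial_\theta$ annihilates $\phi$.
Therefore
$$
\tilde q_\tau+u\,\tilde q_\theta=G_\tau+u\,G_\theta
=\ell'+\tfrac12B_\theta\,f^2+o(1),
$$
where $G$ is differentiated with $\phi$ fixed. Integrate this identity in
$\theta$. As $N\to\infty$, the factor $f^2$ in the integral of
$B_\theta f^2$ can be replaced by its mean $\frac34$. The integral of
$u\,\tilde q_\theta$ is given by~\eqref{w1}. We obtain
\begin{equation}\label{w2}
\int_0^\theta\tilde q_\tau\,d\theta
=\ell'\,\theta+\Big[B\,\big(\tfrac38-\tfrac12f^2\big)\Big]_0^\theta+o(1).
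\end{equation}
For $\theta=1$ this says that $\tilde\ell'=\ell'+o(1)$, and hence
$\tilde q\,\tilde\ell'/\tilde\ell=\ell'+o(1)$. By~\eqref{w1}
and~\eqref{w2}, the slip~\eqref{slip} of $\tilde\ga$ is, up to a smooth
function of $\tau$,
\[
b-Bf^2-B\,\big(\tfrac38-\tfrac12f^2\big)+o(1).\qedhere
\]
\end{proof}

\noindent{\bf Proof of Proposition~\ref{expand}:}

Start with the isotopy of Lemma~\ref{length}, and fix $k>0$ such that
$\ell'/\ell>k$ on $[\alpha,\beta]$. We allow {\it broken} isotopies, which
are continuous on $[0,1]$ and smooth on each of $[0,\alpha]$,
$[\alpha,\beta]$, $[\beta,1]$. On each piece we use one-sided derivatives
at the endpoints. We shall preserve the following properties:
\begin{enumerate}
\item\label{p1} Outside $[\frac\alpha2,\frac{1+\beta}2]$ the curves are
those of Lemma~\ref{length}.
\item\label{p2} The isotopy is expanding on the pieces $]0,\alpha]$ and
$[\beta,1]$.
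\item\label{p3} $\ell'/\ell>k$ on the piece $[\alpha,\beta]$.
\end{enumerate}
Let $M$ be the maximum over $\tau\in[\alpha,\beta]$ of the oscillation of
$b(\cdot,\tau)$, where $b$ is a slip of the middle piece. We show that if
$M>0$ then it can be reduced to at most $\frac9{10}M$.

Give the curves constant speed, keeping the point $\theta=0$. Adding a
smooth function of $\tau$ to $b$, we can assume that
$0<b<\frac{11}{10}M$. On the middle piece let $A=\sqrt{8b/(5\ell)}$.
Extend $A$ to a continuous function which is smooth on each piece and
vanishes for $\tau\notin[\frac\alpha2,\frac{1+\beta}2]$. Let
$\psi(\tau)=\min\{\beta,\max\{\alpha,\tau\}\}$. Apply Lemma~\ref{wave} to
the three pieces, with the same $\eta$ and $N$. The result is a broken
isotopy which satisfies~\eqref{p1} and~\eqref{p3}.

On the outer pieces $\psi'=0$, so the slip, the speed and $\ell'$ change
by $o(1)$. By~\eqref{arc} and the compactness of
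$[\frac\alpha2,\alpha]\cup[\beta,\frac{1+\beta}2]$, property~\eqref{p2} is
preserved. On the middle piece
$$
\tilde b=b-\tfrac85\,b\,\big(\tfrac38+\tfrac12f^2\big)+o(1)
=\tfrac25\,b\,(1-2f^2)+o(1).
$$
Since $|1-2f^2|\le1$, its oscillation is at most
$\frac45\cdot\frac{11}{10}M+o(1)<\frac9{10}M$.

After finitely many steps $M<\pi k$. Then, by~\eqref{arc}, the middle
piece is also expanding.

Finally we remove the breaks. Near $\tau=\alpha$ convolve $\ga$ in the
variable $\tau$ with a narrow non-negative kernel, patch the result to
$\ga$ with a fixed cutoff function of $\tau$, and project radially to
$S^2$. As the kernel gets narrower the new curves converge to the old
ones in $C^2$, uniformly in $\tau$. For each $\tau$ the new velocity is
uniformly close either to the old velocity or, with $\tau$ close to
$\alpha$, to a convex combination of $\ga_\tau(\cdot,\alpha^-)$ and
$\ga_\tau(\cdot,\alpha^+)$ whose weights do not depend on $\theta$. The
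inequalities which define expansion are strict and are linear in the
velocity, so they persist. The same applies at $\tau=\beta$.
\qed

\section{Conical points.}\label{Scone}

Let $\ga$ be an isotopy given by Proposition~\ref{expand}. Let
$0<3\tau_1<\tau_2<1$, and let $m(\theta,\tau)>0$ be a smooth function such
that for $0\le\tau\le3\tau_1$ the family $c=m\,\ga$ traces the
curves~\eqref{saddle}. For $\e>0$ let $S_\e\subset\re^3$ be the image of
\begin{equation}\label{patch}
X(R,\theta)=R\;c(\theta,\tau),\qquad \tau=\e\,\arsinh R,\qquad
0\le R\le\sinh\tfrac1\e .
\end{equation}
Write $r=|X|=mR$ and
$$
Z_\e=\{\tau<\tau_2\}\subset S_\e,\qquad
D_\e=\big\{\,r\le\tfrac12\,(\min m)\,\sinh\tfrac1\e\,\big\}\subset S_\e .
$$
Since $\sinh\frac{\tau_2}\e/\sinh\frac1\e\to0$ as $\e\to0$, for small
$\e$ the closure of $Z_\e$ lies in the interior of $D_\e$. The set $D_\e$
does not meet $\{R=\sinh\frac1\e\}$.

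\begin{Proposition}\label{vertex}
If $\e$ is small enough then $S_\e$ is a smoothly embedded disc.
Moreover, there are $T_0,\mu_0>0$, depending on $\e$, such that every
maximal geodesic segment in $D_\e$ which meets $Z_\e$ is dispersing, has
length at most $T_0$, and satisfies $\int K\,ds\le-\mu_0$.
\end{Proposition}

In this section $C$ denotes positive constants which do not depend on
$\e$. Let $\nu$ be the unit normal of $S_\e$ and $\mathrm{II}$ its second
fundamental form.

\begin{Lemma}\label{est}
For small $\e$ the set $S_\e$ is a smoothly embedded disc, and
\begin{enumerate}
\item\label{e1} $|X\cdot\nu|\le C\e\,r$,\quad
$\Vert\mathrm{II}\Vert\le C/r$\quad and\quad $|K|\le C\e/r^2$.
\item\label{e2} $\big|\,r^2K/\e-\ka v\,\big|\le C\,(\e+R^{-2})$ where
$R\ge1$.
\item\label{e3} $K\le-\e^2/\big(C\,(1+r^2)\big)$ where $\tau\le3\tau_1$.
\end{enumerate}
\end{Lemma}

\begin{proof}
Where $\tau\le3\tau_1$, the set $S_\e$ is the graph of
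$z=R\,\tau(R)\sin2\vartheta$ in polar coordinates $(R,\vartheta)$ of the
$(x,y)$-plane. This function equals $2\e\,xy\,(\arsinh R)/R$, so it is
smooth at the origin. Its gradient is bounded by $C$, and
$$
\det\Hess z=(2\tau_R+R\,\tau_{RR})\Big(\tau_R-\frac{3\tau}R\Big)
\sin^22\vartheta-4\,\tau_R^2\,\cos^22\vartheta .
$$
Here $\tau_R=\e/\sqrt{1+R^2}$, $\ 2\tau_R+R\,\tau_{RR}\ge\tau_R$ and
$\tau/R\ge\tau_R$. Thus $\det\Hess z\le-2\tau_R^2$, which
gives item~\eqref{e3}.

For $R>0$ use the coordinate $t=\log R$. Then $0\le\tau_t,\,\tau_{tt}\le\e$,
and $\tau_t+\tau_{tt}=\e\,(1+O(R^{-2}))$ for $R\ge1$. We have
\begin{gather*}
X_t=R\,(c+\tau_t\,c_\tau),\qquad X_\theta=R\,c_\theta,\qquad
X_{\theta\theta}=R\,c_{\theta\theta},\\
X_{tt}=X_t+R\,\big((\tau_t+\tau_{tt})\,c_\tau+\tau_t^2\,c_{\tau\tau}\big),
\qquad X_{t\theta}=X_\theta+R\,\tau_t\,c_{\theta\tau}.
\end{gather*}
Since $c\times c_\theta=m^2q\,n$, the map $X$ is an immersion for small
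$\e$, with $\nu=n+O(\e)$ and
$|X_t\times X_\theta|^2=R^4\,(m^4q^2+O(\e))$. Also
$X\cdot\nu=-R\,\tau_t\,c_\tau\cdot\nu$ and
\begin{gather*}
X_{tt}\cdot\nu=R\,\big((\tau_t+\tau_{tt})\,c_\tau\cdot n+O(\e^2)\big),
\qquad X_{t\theta}\cdot\nu=O(\e R),\\
X_{\theta\theta}\cdot\nu=R\,\big(c_{\theta\theta}\cdot n+O(\e)\big).
\end{gather*}
By~\eqref{kv}, $r^2K=(\tau_t+\tau_{tt})\,\ka v+O(\e^2)$. Items~\eqref{e1}
and~\eqref{e2} follow.

Suppose that $X(R,\theta)=X(R',\theta')\ne0$. Then
$\ga(\theta,\tau)=\ga(\theta',\tau')$. The curves $\ga^\tau$ are uniformly
bi-Lipschitz embeddings, so $d(\theta,\theta')\le C\,|\tau-\tau'|$.
Comparing norms,
$$
|t-t'|=|\log m(\theta,\tau)-\log m(\theta',\tau')|
\le C\,|\tau-\tau'|\le C\e\,|t-t'| .
$$
For small $\e$ this forces $t=t'$ and $\theta=\theta'$.
\end{proof}

\noindent{\bf Proof of Proposition~\ref{vertex}:}

Along a geodesic, by Lemma~\ref{est}.\eqref{e1},
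$$
\tfrac{d^2}{ds^2}\big(\tfrac12r^2\big)
=1+(X\cdot\nu)\;\mathrm{II}(\dot X,\dot X)\ge1-C\e\ge\tfrac12 .
$$
Let $J$ be the domain of a maximal geodesic segment in $D_\e$ which meets
$Z_\e$. Then $J$ is compact, its length is bounded in terms of $\e$, and
$r$ attains its minimum $p$ at an interior point of $J$. Take this point
as $s=0$. Then
\begin{equation}\label{rs}
p^2+\tfrac12s^2\le r(s)^2\le(p+|s|)^2,\qquad\qquad s^2\,|K(s)|\le C\e .
\end{equation}
Let $\tau^0$ be the value of $\tau$ at $s=0$. Since the segment meets
$Z_\e$, we have $p\le C\,e^{\tau_2/\e}$ and $\tau^0\le\tau_2+C\e$.

It is enough to prove that for small $\e$
\begin{equation}\label{goal}
\int_JK\,ds\le-\de\int_J|K|\,ds\qquad\text{and}\qquad
\int_JK\,ds\le-\mu_0(\e)<0,
\end{equation}
where $\de\in\,]0,1]$ does not depend on $\e$. Indeed, by~\eqref{rs} the
first condition in Definition~\ref{disp} then holds for small $\e$.

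\smallskip
{\it Case $\tau^0\le\tau_1$.}
For $|s|\le1$ we have $r\le C\,e^{\tau_1/\e}$, and so $\tau\le3\tau_1$. By
Lemma~\ref{est}.\eqref{e3} the negative part of the curvature satisfies
$$
\int_JK^-\,ds\ge C^{-1}\,\e^2\,e^{-2\tau_1/\e}.
$$
The curvature can be positive only where
$r\ge r_1:=C^{-1}e^{3\tau_1/\e}$. Hence
$$
\int_JK^+\,ds\le\int_\re\frac{C\e\;ds}{\max\{r_1^2,\,s^2/2\}}
\le C\e\,e^{-3\tau_1/\e}.
$$
For small $\e$ we get $\int_JK^+\le\frac13\int_JK^-$. This
gives~\eqref{goal} with $\de=\frac12$.

\smallskip
{\it Case $\tau^0\ge\tau_1$.}
By~\eqref{rs} and Lemma~\ref{est}.\eqref{e1}, $\int_J|K|\,ds\le C\e/p$. So
\eqref{goal} follows if there is $a>0$ such that, for all small $\e$ and
all these segments,
\begin{equation}\label{kick}
\frac p\e\int_JK\,ds\le-a .
\end{equation}
Suppose that there is no such $a$. Then there are $\e_j\to0$ and segments
for which the left side of~\eqref{kick} is at least $-1/j$. We can assume
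that $\tau^0_j\to\tau^*\in[\tau_1,\tau_2]$. Observe that $p_j\to\infty$
and $p_j/\sinh\frac1{\e_j}\to0$. Therefore the rescaled parametrizations
$(t,\theta)\mapsto X(p_je^t,\theta)/p_j$ converge, in $C^\infty$ on
compact subsets of $\re\times\T$, to $e^t\,c(\theta,\tau^*)$. The limit
parametrizes the cone over $\ga^{\tau^*}$.

By~\eqref{rs} the domains of the rescaled geodesics exhaust $\re$, and on
bounded time intervals these geodesics stay in a compact subset of
$\re\times\T$. A subsequence converges to a complete geodesic of the cone
whose least distance to the apex is $1$. When the cone is developed onto
the plane this geodesic becomes a straight line. So $r^2=1+s^2$ along it,
and its radial projection runs over an arc $E\subset\ga^{\tau^*}$ of
length $\pi$, with $d\sigma=ds/(1+s^2)$. Now
$$
\frac p\e\int_JK\,ds=\int_J\frac{r^2K}{\e}\;\frac{p\,ds}{r^2}.
$$
The first factor in the last integral is bounded, and by
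Lemma~\ref{est}.\eqref{e2} it converges to $\ka v$ along the rescaled
geodesics. By~\eqref{rs} and dominated convergence the integral tends to
$\int_E\ka v\,d\sigma$. This is negative because $\ga$ is expanding at
$\tau^*$, and we have a contradiction.
\qed

\section{Hyperbolicity.}\label{Shyp}

Fix a smooth even function $\rho$ such that $\rho(u)=|u|$ for $|u|\ge1$
and $\rho''>0$ on $]-1,1[$. The function $\rho-u\rho'$ vanishes at $\pm1$
and has derivative $-u\rho''$, so it is positive on $]-1,1[$.

\begin{Lemma}\label{edge}
Let $\mu>0$ and let $w(x)>0$ be smooth with $w''<0$. Then the graph of
$$
z=\mu\,w(x)\,\rho\big(y/w(x)\big)
$$
has negative curvature where $|y|<w(x)$. Elsewhere it coincides with
$z=\mu|y|$.
\end{Lemma}

\begin{proof}
With $u=y/w$ we have
$$
z_{yy}=\frac{\mu\,\rho''}w,\qquad
z_{xy}=-\frac{\mu\,u\,w'\rho''}w,\qquad
z_{xx}=\mu\,w''\,(\rho-u\rho')+\frac{\mu\,u^2\,(w')^2\rho''}w .
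$$
Hence $\det\Hess z=\mu^2\,w''\,\rho''\,(\rho-u\rho')/w$.
\end{proof}

\noindent{\bf Proof of Theorem~\ref{TC}:}

Moving the vertices slightly, we can assume that no two adjacent faces of
$P$ are coplanar.

\smallskip
{\it The edges.}
For an edge $e$ of length $L_e$ choose euclidean coordinates in which
$e=[0,L_e]\times\{(0,0)\}$ and the two adjacent faces lie in
$z=\mu_e|y|$, with $\mu_e>0$. For $\om_0>0$ consider the double cone
$$
B_e=\big\{\,|y|\le3\om_0\min\{x,L_e-x\},\quad
|z|\le3\om_0\,\mu_e\min\{x,L_e-x\}\,\big\}.
$$
If $\om_0$ is small then these sets meet one another only at vertices,
and $P\cap B_e=\{z=\mu_e|y|\}\cap B_e$. Suppose that for each edge we are
given a smooth function $w_e$ on $]0,L_e[$ with
\begin{equation}\label{we}
0<w_e(x)\le2\om_0\min\{x,L_e-x\},\qquad w_e''<0 .
\end{equation}
Replace $P\cap B_e$ by the graph of Lemma~\ref{edge}. We obtain a surface
$P_w$ with a homeomorphism $P\to P_w$ which moves points by $O(\om_0)$.
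Away from the vertices $P_w$ is smooth and has $K\le0$. A point where
$K=0$ lies in the interior of a face of $P$, and $P_w$ is tangent to the
face there.

\smallskip
{\it The links.}
Put a vertex $o$ at the origin, and measure $x$ from $o$ on all the edges
at $o$. For $\om_0\le\om\le2\om_0$, round the edges of the tangent cone of
$P$ at $o$ by the formula of Lemma~\ref{edge} with $w(x)=\om x$. The
result is a cone $\mathcal C_\om$ over a smooth simple closed curve in
$S^2$. Let $\Ga^\tau$ be this curve for $\om=\om_0\,(2-\tau)$,
$0\le\tau\le1$. As $\om_0\to0$ its length tends to the cone angle at $o$.
Fix $\om_0$ so small that these lengths exceed $2\pi$ at all vertices.

Near the direction of an edge $e$, the isotopy $\Ga$ is the radial
projection of $y\mapsto\big(1,\,y,\,\mu_e\,\om\,\rho(y/\om)\big)$.
By~\eqref{kv}, $\ka v$ has there the sign of $-\rho''\,(\rho-u\rho')$,
where $u=y/\om$. Thus $\ka v<0$ on the open rounded corners and $\ka v=0$
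elsewhere. The arcs between the corners are shorter than $\pi$, because
the faces are triangles. So $\Ga$ is expanding. Let $\ga$ be the isotopy
given by Proposition~\ref{expand}.

Let $H>0$ be a smooth function on $\re^3\setminus\{0\}$, homogeneous of
degree one, which for each edge $e$ at $o$ is equal to the coordinate $x$
on $B_e$. Put $H(0)=0$. Choose $m$, $\tau_1$, $\tau_2$ as in
section~\ref{Scone}, and such that for $\tau$ in a neighbourhood of
$[\tau_2,1]$ the family $c=m\,\ga$ traces the curves
$\mathcal C_{\om_0(2-\tau)}\cap\{H=1\}$. We do this at every vertex.

\smallskip
{\it The surface.}
Fix a small $x_0>0$. Let $\e<1$ be so small that
Proposition~\ref{vertex} applies at all the vertices, and let
$\lambda=x_0/\sinh\frac1\e$. Define
$$
w_e(x)=\om_0\,x\,\big(2-\e\,\arsinh(x/\lambda)\big)
\qquad\text{for }0<x\le x_0 .
$$
Then $w_e''<0$ and $w_e'(x_0)\ge\om_0\,(1-\e)>0$. So $w_e$ has a smooth
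extension to $]0,L_e[$ with $w_e''<0$ and $w_e(L_e-x)=w_e(x)$. By
concavity it satisfies~\eqref{we}.

Since $x_0$ is small and $H=x$ on the sets $B_e$ at $o$, for
$0<R\le\sinh\frac1\e$ we have
$$
P_w\cap\{H=\lambda R\}=\mathcal C_{\om_0(2-\tau)}\cap\{H=\lambda R\},
\qquad\tau=\e\,\arsinh R .
$$
Comparing with~\eqref{patch}, the discs $P_w\cap\{H\le x_0\}$ and
$\lambda S_\e$ coincide for $\tau$ in a neighbourhood of $[\tau_2,1]$. At
every vertex replace the first disc by the second one, and call the
result $\Si$. The only new part at $o$ is $\lambda Z_\e$, which shrinks to
$o$ as $\e\to0$. For small $\e$ it lies in $\{H<x_0\}$, and in this set
$\Si$ consists only of points of the embedded disc $\lambda S_\e$. Hence
$\Si$ is a smooth embedded surface. There is a homeomorphism $P\to\Si$
which is as close to the inclusion as we wish, if $\om_0$ and then $\e$
are small.

\smallskip
{\it The geodesic flow.}
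Let $Z$ be the union over the vertices of the sets $\lambda Z_\e$. Then
$K\le0$ on $\Si\setminus Z$. The sets $\lambda D_\e$ of different vertices
are disjoint. Given a complete geodesic, consider the maximal time
intervals which it spends in one of these sets and during which it meets
$Z$. By Proposition~\ref{vertex} they satisfy item~\eqref{c2} of
Proposition~\ref{crit2}.

Suppose that a complete geodesic avoids $Z\cup\{K<0\}$. By connectedness
it stays in the interior of one face of $P$, and $\Si$ is tangent to that
face along it. Its acceleration in $\re^3$ is then both tangent and
normal to the face. So it is a complete straight line contained in a
triangle, which is absurd. Thus item~\eqref{c1} also holds, and $\Si$ is
Anosov.
\qed

\bigskip
\noindent{\bf Proof of Theorem~\ref{TA}:}

Apply Theorem~\ref{TC} to the polyhedral surface of
Proposition~\ref{poly}.
\qed

\bigskip
\noindent{\bf Proof of Corollary~\ref{CB}:}

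Let $\Si$ be given by Theorem~\ref{TA}. Anosov vector fields form a $C^1$
open set, so Anosov metrics on $\Si$ form a $C^2$ open set.

(1). After a homothety, $\Si\subset\{|X|<\frac12\}$. Write
$\Si=\{u=0\}$, where $u$ is smooth, has $0$ as a regular value and is
positive outside $\Si$. Let $u_1$ be a polynomial which is $C^4$ close to
$u$ on $\{|X|\le2\}$. For large $j$ the polynomial $u_1+|X|^{2j}$ is
positive on $\{|X|\ge\frac12\}$ and is $C^4$ close to $u$ on
$\{|X|\le\frac12\}$. Its zero set is a regular level which is $C^3$ close
to $\Si$, so it is Anosov.

(2). Identify $\re^3$ isometrically with the tangent space at a point of
the open set. As $\lambda\to0$, the metrics induced on $\Si$ by
$X\mapsto\exp(\lambda X)$, divided by $\lambda^2$, converge smoothly to
the original metric.
\qed

\appendix

\section{Polyhedra with large cone angles}\label{apa}

Closed polyhedra with all cone angles larger than $2\pi$ are known to
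exist, see for example~\cite{BMS}. We give a construction which works in
each genus.

\begin{Proposition}\label{poly}
For every $g\ge2$ there is a polyhedral surface of genus $g$ in $\re^3$
all of whose cone angles are larger than $2\pi$.
\end{Proposition}

\begin{proof}
Let $Q_0\subset\re^2$ be a strictly convex polygon with $g+2$ vertices,
divided by diagonals into triangles $Q_1,\dots,Q_g$. Let $\mathcal G$ be
the graph formed by the sides and these diagonals. Since $g\ge2$, no two
vertices of degree two are adjacent in $\mathcal G$. Fix a small $\mu>0$.
Put $h(p)=1$ at the vertices of degree two and $h(p)=1+\mu$ at the
others. Let $p^\pm=(p,\pm h(p))\in\re^3$.

For $0\le i\le g$ choose an interior point $o_i$ of $Q_i$ and a small
$\eta_i>0$. For each vertex $p$ of $Q_i$ let
$$
p_i=\big((1-\eta_i)\,p+\eta_i\,o_i,\ 0\big)\in\re^3 .
$$
These points span a smaller homothetic copy $Q_i'$ of $Q_i$. For each
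side $pq$ of $Q_i$, oriented counterclockwise, take the four triangles
$$
(p^\pm,q^\pm,q_i),\qquad(p^\pm,q_i,p_i).
$$
For fixed $i$ these triangles form an annulus shaped like an hourglass,
with waist $\partial Q_i'$. Let $P$ be the union of the $g+1$ annuli.

\smallskip
{\it Embedding.}
The upper half of the $i$-th annulus is the graph of a piecewise linear
function $f_i\ge0$ on the collar
$N_i=Q_i\setminus\operatorname{int}Q_i'$, which vanishes only on
$\partial Q_i'$. The lower half is its mirror image. The functions
$f_1,\dots,f_g$, extended by zero to the $Q_i'$, fit together into a
Lipschitz function $f$ on $Q_0$, and $f=f_0$ on $\partial Q_0$.

Fix $\eta_1,\dots,\eta_g$ first. Along the segments from $\partial Q_0$
towards $o_0$, the function $f_0$ decreases at a rate which tends
uniformly to infinity as $\eta_0\to0$. So for small $\eta_0$ we have
$f_0<f$ on $N_0\setminus\partial Q_0$. Then the annuli meet only along the
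two copies of $\mathcal G$ formed by the segments $p^+q^+$ and $p^-q^-$.
Near a point of the upper copy, $P$ is either the graph of $f$, or the
union of the graphs of $f$ and $f_0$ glued over $\partial Q_0$. Hence $P$
is a polyhedral surface. Its Euler characteristic is
$2\,\chi(\mathcal G)=2-2g$.

\smallskip
{\it The vertices $p^\pm$.}
As all the $\eta_i$ tend to $0$, the surface tends to a double copy of
the vertical walls over $\mathcal G$. The cone angle at $p^\pm$ tends to
$$
2\sum_{q}\Big(\frac\pi2+\arctan\frac{h(q)-h(p)}{|q-p|}\Big),
$$
where $q$ runs over the neighbours of $p$ in $\mathcal G$. If $p$ has
degree two then both neighbours are higher, and the limit exceeds $2\pi$.
Otherwise the limit is at least $3\pi-O(\mu)>2\pi$. So these cone angles
exceed $2\pi$ when the $\eta_i$ are small.

\smallskip
{\it The vertices $p_i$.}
Let $e_1$, $e_2$ be the unit vectors along the two sides of $Q_i'$
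issuing from $p_i$. Let $\alpha_j$ be the angle between $e_j$ and
$p^+-p_i$. By the mirror symmetry and the triangle inequality in $S^2$,
the cone angle at $p_i$ is at least $2(\alpha_1+\alpha_2)$. The
horizontal component of $p^+-p_i$ is $-\eta_i\,(o_i-p)$, and $o_i-p$ is a
positive combination of $e_1$ and $e_2$. Since $e_j\cdot(e_1+e_2)>0$, we
get $(p^+-p_i)\cdot(e_1+e_2)<0$. This means that
$\cos\alpha_1+\cos\alpha_2<0$, that is, $\alpha_1+\alpha_2>\pi$.
\end{proof}

\end{document}
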